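\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fC}{\mathfrak{C}}

\title[Period, index and symbol length over complete rings]{Period, index and symbol length over $p$-adically complete rings}
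\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16K50, 12G05, 14F20, 14G22}
\keywords{Period-index problem, $p$-rank, symbol length, affinoid algebra, \'etale cohomology}

\begin{document}

\begin{abstract}
Let $R$ be a noetherian $p$-adically complete ring of dimension $d$ such that $R/pR$ is finite over its $p$-th powers, and let $n$ bound the $p$-ranks of its residue fields at maximal ideals. We prove a period-index theorem for $R[1/p]$ in every dimension and every cohomological degree $q\geq 1$. Once a primitive $p$-th root of unity is present, each class in $H^q(R[1/p],\Z/p)$ is split by extracting at most $2(n+d)d^{3q-3}$ successive $p$-th roots. This covers affinoid algebras and complete local rings with arbitrary singularities. We deduce a bound for the symbol length of these classes. For any prime, the method also reduces the period-index problem in all degrees over the fraction field of a complete local domain, in which that prime is invertible, to fields of smaller dimension.
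\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $\xi$ be a $p$-primary Galois cohomology class of positive degree over a field $F$. Its \emph{period} $\per(\xi)$ is its order. By its \emph{index} $\ind(\xi)$ we mean the largest power of $p$ dividing the degree of every finite extension of $F$ which splits $\xi$. The period-index problem asks for an exponent $N$, independent of the class, such that $\ind(\xi)\mid\per(\xi)^N$. For Brauer classes, the least exponent that works over all finite extensions of $F$ is the Brauer $p$-dimension $\Br_p\dim(F)$. A companion problem asks how many symbols are needed to write $\xi$. We refer to \cite{Kra,HHK23} for both problems in higher degree.

Suppose that $K$ is a complete discretely valued field of characteristic $0$ whose residue field $\kappa$ has characteristic $p$. Parimala and Suresh found that the problem for $K$ is governed by the $p$-rank of $\kappa$, the integer $n$ with $[\kappa:\kappa^p]=p^n$.

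\begin{theorem}[\cite{PS}, Theorem 2.7]
If $n\geq 1$, then $\lfloor n/2\rfloor\leq \Br_p\dim(K)\leq 2n$.
\end{theorem}

Bhaskhar and Haase \cite{BH} lowered the upper bound to $n+1$ for $n\leq 3$ by estimating symbol lengths, and conjectured that $n\leq\Br_p\dim(K)\leq n+1$ always holds. Chipchakov \cite{Chi} proved the lower bound. For odd $p$, Srimathy proved the upper bound, together with its analogue in higher degree (see the account in \cite[\S1]{Dut}). Dutta then found the optimal exponent in each degree.

\begin{theorem}[\cite{Dut}, Theorem 3.2]
If $p$ is odd and $2\leq q\leq n+2$, then every class in $H^q(K,\mu_p^{\otimes (q-1)})$ has index dividing $p^{n+3-q}$.
\end{theorem}

These results concern the ring $R[1/p]$ for a $p$-adically complete ring $R$ of dimension one. Patching gives bounds one dimension higher, for curves over complete discretely valued fields \cite{HHK09,PS,HHK23}. In this paper we show that the $p$-rank controls the period-index problem in all dimensions and all degrees.

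We say that a ring $R$ is \emph{of type $(n,d)$}, where $d\geq 1$, if it is noetherian and $p$-adically complete of dimension at most $d$, the ring $R/pR$ is finite over its subring of $p$-th powers, and the residue fields of $R$ at maximal ideals have $p$-rank at most $n$. A complete noetherian local ring of dimension $d$ with residue field $\kappa$ is of this type. Every $K$-affinoid algebra of dimension $d-1$ has the form $R[1/p]$ with $R$ of this type. We write $\zeta_p$ for a root of the $p$-th cyclotomic polynomial.

\begin{theorem}[Theorem \ref{main}]\label{introA}
Let $R$ be of type $(n,d)$, let $A=R[1/p]$, and suppose that $\zeta_p\in A$. Let $q\geq 1$ and put
\[N=2(n+d)\,d^{3q-3}.\]
For every $\xi\in H^q(A,\Z/p)$ there are rings
\[A=B_0\subset B_1\subset\dots\subset B_N,\qquad B_{i+1}=B_i[y]/(y^p-f_i),\quad f_i\in B_i,\]
such that $\xi$ vanishes in $H^q(B_N,\Z/p)$.
\end{theorem}

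The bound does not depend on $p$, on the absolute ramification, or on the singularities of $R$. It gives a period-index bound with exponent $N$ for all powers of $p$, without any assumption on roots of unity (Corollary \ref{index}). That \'etale cohomology classes can be killed by some finite cover is a general fact \cite{Bha}; the content of the theorem is the bound on the degree. We know of no earlier bound of this kind in the literature when $d\geq 3$ and $q\geq 3$. For complex Stein spaces, compare the period-index theorem of Antieau and Williams in degree two \cite{AW} and Benoist's work on killing classes by finite covers \cite{Ben}.

The norm residue theorem expresses a class over a field as a sum of symbols, but gives no control on their number. For the classes above we obtain such control.

\begin{theorem}[Theorem \ref{symbols}]\label{introB}
In Theorem \ref{introA}, let $A$ be a domain with fraction field $F$. The image of $\xi$ in $H^q(F,\Z/p)$ is inflated from a finite Galois group of order at most $C$, and is a sum of at most $C$ symbols, where $C$ depends only on $p$, $n$, $d$ and $q$.
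\end{theorem}

The global part of the proof works for any prime $\ell$ and for rings complete along any element. It yields an analogue, in every dimension, of the theorems of Harbater, Hartmann and Krashen which bound indices in terms of residue fields \cite{HHK09,HHK23}.

\begin{theorem}[Theorem \ref{fields} and Corollary \ref{three}]\label{introC}
Let $R$ be a complete noetherian local domain of dimension $d\geq 1$ with fraction field $F$, let $\ell$ be a prime invertible in $R$, and let $q\geq 1$. Suppose that all classes in $H^j(E,\Z/\ell)$, $2\leq j\leq q$, have index dividing $\ell^s$ whenever $E$ is a finitely generated extension of a residue field $\kappa(\fp)$ of $R$, of transcendence degree less than $\hgt\fp$. Then every class in $H^q(F,\Z/\ell)$ has index dividing $\ell^{(s+2d)d^{3q-3}}$.

In particular, there is an absolute constant $c$ such that every class of positive degree in $H^*(\mathbb{C}((x,y,z)),\Z/\ell)$ has index dividing $\ell^c$, for every prime $\ell$.
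\end{theorem}

We do not expect these exponents to be optimal. We also stress that Theorems \ref{introA} and \ref{introB} concern classes defined over the ring $R[1/p]$. They do not bound the index of arbitrary classes over its fraction field, nor over function fields of projective varieties.

The proof has a local part and a global part. The completed residue fields of $R[1/p]$ need not be discretely valued and can have defect, so Kato's filtration does not apply to them directly (see \cite{ILM} for its extension to dense value groups). We replace it by a counting argument which shows that these fields have bounded $p$-rank in an approximate sense. To pass from local to global, we cut the analytic spectrum along the level sets of a bounded number of functions. The Mayer--Vietoris sequence trades a class of degree $q$ for classes of degree $q-1$ on the cuts. The covers which split these must then be extended to the whole space. This is possible because we only use covers given by successive monic equations, whose coefficients can be perturbed freely.

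The paper is organized as follows. Section \ref{prelim} introduces these covers and proves the necessary continuity statements. Section \ref{local} treats valued fields. Section \ref{global} contains the gluing argument and the proofs of Theorems \ref{introA} and \ref{introC}. Section \ref{length} deals with symbol length. Section \ref{examples} gives examples and ends with a question on the optimal exponent.

\section{Preliminaries}\label{prelim}

Fix a prime $\ell$. Unless stated otherwise, the rings whose cohomology we consider are commutative algebras over $\Z[1/\ell,\zeta_\ell]$. We identify $\mu_\ell$ with $\Z/\ell$ and write $H^q(B)$ for the \'etale cohomology group $H^q(\Spec B,\Z/\ell)$. Over a field, $H^q$ is generated by symbols $(a_1,\dots,a_q)$, by the norm residue theorem \cite{Voe}.

\subsection{Towers}

\begin{definition}
A \emph{step} over a ring $B$ is an algebra $B[y]/(P)$, where $P$ is monic of degree divisible by $\ell$ but not by $\ell^2$. The step is \emph{radical} if $P=y^\ell-f$ with $f\in B$. A \emph{tower of height $N$} is a succession of $N$ steps. For $\xi\in H^q(B)$, let $h(\xi)$ be the least height of a tower which splits $\xi$, and let $h^{\mathrm{rad}}(\xi)$ be the least height of a radical tower which does so. Either number is $\infty$ if there is no such tower.
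\end{definition}

A tower is a finite free algebra. It need not be \'etale or reduced. Heights add under tensor product, and $h$ does not increase under base change. If $B'$ is a tower of height $N$, then $h(\xi)\leq N+h(\xi_{B'})$.

Except for Lemma \ref{sylow}, every statement about $h$ in this section and in \S\S\ref{gluing}--\ref{transfersec} also holds for $h^{\mathrm{rad}}$. One uses the same proof, with radical towers throughout.

\begin{lemma}\label{product}
If $\xi=(\xi_i)$ is a class over a finite product of rings, then $h(\xi)=\max_i h(\xi_i)$.
\end{lemma}
\begin{proof}
Choose splitting towers on the factors, and add steps to make their heights equal. If $k$ is prime to $\ell$, then $B[y]/(P(y^k))$ is a step which receives a map from $B[y]/(P)$. Using this at each stage, and base changing the later steps, we can make the degrees of corresponding steps equal on all factors. The product is then a tower.
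\end{proof}

\begin{lemma}\label{sylow}
If $\xi$ is a class over a field $L$ and $\ind(\xi)\mid \ell^s$, then $h(\xi)\leq s+1$.
\end{lemma}
\begin{proof}
Choose a separable splitting field $E$ whose degree is not divisible by $\ell^{s+1}$. Let $L'=L[y]/(P)$ be the fixed field of an $\ell$-Sylow subgroup in the Galois closure of $E/L$. Some factor of $E\otimes_L L'$ has degree dividing $\ell^s$ over $L'$, and is therefore a tower of height at most $s$ over $L'$. Base change this tower to the step $L[y]/(P(y^\ell))$.
\end{proof}

The next lemma starts our induction on the cohomological degree.

\begin{lemma}\label{degreeone}
Let $B$ be noetherian of dimension at most $d-1$. Then $h^{\mathrm{rad}}(\xi)\leq 2d-1$ for all $\xi\in H^1(B)$.
\end{lemma}
\begin{proof}
The class is given by an invertible module $M$ with an identification $M^{\otimes \ell}=B$. By Forster's theorem, $M$ has $d$ generators. Suppose that $M$ is generated by $s_1,\dots,s_m$ with $m\geq 2$, and write $\sum\lambda_i s_i^\ell=1$ with $\lambda_i\in B$. Adjoin $y_1,y_2$ with $y_1^\ell=\lambda_1$ and $y_2^\ell=-\lambda_2$. At a prime where
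\[y_1s_1-y_2s_2,\ s_3,\ \dots,\ s_m\]
all vanish, the sum $\sum\lambda_is_i^\ell$ would vanish too. So these $m-1$ elements generate the extended module. After at most $2(d-1)$ steps, $M$ has a single generator $s$. Adjoining an $\ell$-th root of the unit $s^\ell$ now splits $\xi$.
\end{proof}

\subsection{Tate rings}\label{tate}

\begin{definition}
A \emph{ring of level $d$} is a ring $A=R[1/t]$, where $R$ is noetherian and $t$-adically complete, $t$ is a nonzerodivisor in $R$, and $\dim R\leq d$. The pair $(R,t)$ is part of the data.
\end{definition}

Such a ring is a complete Tate ring. Since $t$ lies in every maximal ideal of $R$, we have $\dim A\leq d-1$, and a ring of level $0$ is zero. Let $X(A)$ be the space of multiplicative seminorms $f\mapsto |f(x)|$ on $A$ which are bounded by $1$ on $R$ and satisfy $|t(x)|=1/2$. It is compact for the topology of pointwise convergence. We denote the completed residue field at $x$ by $\cH(x)$. An element of $A$ is a unit if and only if it vanishes nowhere on $X(A)$. It is topologically nilpotent if and only if its absolute value is everywhere less than $1$. For these facts see \cite[\S\S1.2--1.3]{Ber}.

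In what follows an \emph{interval} is a set $[\rho,\rho']$ with $\rho\in 2^{\Q}\cup\{0\}$, $\rho'\in 2^\Q$ and $\rho\leq\rho'$. A \emph{box} is a product of intervals. A \emph{domain} is a subset
\[U=\{|g_1|\in I_1,\dots,|g_m|\in I_m\},\qquad g_i\in A,\]
of the adic spectrum $\Spa A$, formed with respect to the integral closure of $R$. Here the inequality $|g|\leq 2^{-a/b}$ means $|g^b|\leq |t^a|$. A domain is a rational subset, and we write $A_U$ for its ring of functions and $\xi|_U$ for the image of a class in $H^q(A_U)$. We will use the following standard facts; see \cite[Chapter 1]{Hub}.

\begin{enumerate}
\item The space $X(A_U)$ is the subspace of $X(A)$ cut out by the same inequalities, with the same completed residue fields. The localization of $A$ at those $g_i$ with $0\notin I_i$ has dense image in $A_U$.
\item The ring $A_U$ has level $d$. Indeed, a ring of definition is obtained by adjoining finitely many fractions to $R$ and completing, and neither operation increases the dimension.
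\item A finite $A$-algebra $B$ has level $d$, as it has a ring of definition finite over $R$. If $y\in X(B)$ lies over $x\in X(A)$, then $\cH(y)$ is finite over $\cH(x)$.
\end{enumerate}

We also need Huber's comparison theorem \cite[Theorem 3.2.1 and Corollary 3.2.2]{Hub}: the natural map
\[H^q(\Spec A,\Z/\ell)\longrightarrow H^q(\Spa A,\Z/\ell)\]
is an isomorphism for all $q$. This holds whether or not $\ell$ is invertible in $R$. Hence, if $\Spa A=U\cup V$ where $U$ and $V$ are finite disjoint unions of domains, there is an exact sequence
\begin{equation}\label{MV}
H^{q-1}(A_{U\cap V})\xrightarrow{\ \partial\ } H^q(A)\longrightarrow H^q(A_U)\oplus H^q(A_V),
\end{equation}
compatible with passage to finite $A$-algebras.

Finally, let $x\in X(A)$ and let $\fp=\{r\in R: |r(x)|<1\}$ be its center. Abhyankar's inequality \cite{Abh} gives
\begin{equation}\label{abh}
\dim_\Q\bigl(|\cH(x)^*|\otimes\Q\bigr)+\operatorname{trdeg}\bigl(\widetilde{\cH(x)}/\kappa(\fp)\bigr)\leq \hgt\fp,
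\end{equation}
where the tilde denotes the residue field. The first term is at least $1$, since $|t(x)|=1/2$.

\subsection{Continuity}

Gabber's theorem \cite{Gab} states that $H^q(S)\to H^q(S/I)$ is bijective for every henselian pair $(S,I)$. It applies equally to finite $S$-algebras. We combine it with the fact that \'etale cohomology commutes with filtered colimits of rings.

\begin{lemma}\label{hensel}
Let $S$ be a filtered colimit of complete Tate rings along continuous maps, and let $T\subset S$ be the set of images of topologically nilpotent elements. Let $S^+$ be a subring of $S$ containing $T$, and let $I\subset T$ be an ideal of $S^+$. Then $(S^+,I)$ is henselian.
\end{lemma}
\begin{proof}
By the geometric series, $1+T$ consists of units of $S^+$. So $I$ lies in the Jacobson radical. By Gabber's criterion \cite[Tag 09XI]{Sta}, it remains to find a root in $1+I$ of any polynomial
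\[Y^m(Y-1)+a_mY^m+\dots+a_0,\qquad a_i\in I.\]
Hensel's lemma in $\Z[[a_0,\dots,a_m]]$ yields a root $1+z$ with $z\in T$. The equation gives $z=-(1+z)^{-m}\sum a_i(1+z)^i$, which lies in $I$.
\end{proof}

\begin{lemma}\label{approx}
Let $A\to A'$ be a homomorphism to a complete Tate ring. Suppose that the fractions $a/c$, with $a,c\in A$ and $c$ invertible in $A'$, are dense in $A'$. If $\eta\in H^q(A')$ and $h(\eta)\leq N$, then there is a tower $B$ of height $N$ over $A$ such that $B\otimes_AA'$ splits $\eta$.
\end{lemma}
\begin{proof}
Let $B'$ be a tower of height $N$ splitting $\eta$. It is defined by polynomials $P_i\in A'[y_1,\dots,y_i]$, with $P_i$ monic in $y_i$. We first show that $\eta$ remains split when the nonzero coefficients of the $P_i$, other than the leading ones, are moved slightly.

Add a new variable to each of these coefficients, and let $z$ be the tuple of new variables. Choose a topologically nilpotent unit $t\in A'$ and put $S=\varinjlim_k A'\langle z/t^k\rangle$. Let $I\subset S$ be the ideal of series without constant term. Any such series is topologically nilpotent in $A'\langle z/t^k\rangle$ for large $k$, so $(S,I)$ is henselian by Lemma \ref{hensel}. The new polynomials define a tower over $S$ which reduces to $B'$ modulo $I$. By Gabber's theorem it splits $\eta$, and then it already does so over some $A'\langle z/t^k\rangle$. We may now substitute any sufficiently small elements of $A'$ for $z$.

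By density, we can therefore assume that all coefficients come from $A[1/c]$, with $c$ invertible in $A'$. Replacing $y_1,y_2,\dots$ in turn by their products with large powers of $c$ clears the denominators and keeps the equations monic.
\end{proof}

We call a domain a \emph{neighborhood} of $x\in X(A)$ if each $|g_i(x)|$ lies in the interior of $I_i$ relative to $[0,\infty)$. These domains give a neighborhood basis of $x$ in $X(A)$.

\begin{lemma}\label{spread}
Let $A$ be of level $d$ and let $\xi\in H^q(A)$.
\begin{enumerate}
\item[(a)] If $x\in X(A)$ and $h(\xi_{\cH(x)})\leq N$, then $h(\xi|_U)\leq N$ for some neighborhood $U$ of $x$.
\item[(b)] If $f\in A$ and $h(\xi_{A/fA})\leq N$, then some tower of height $N$ over $A$ splits $\xi$ over the domain $\{|f|\leq 2^{-k}\}$ for large $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma \ref{approx}, there is a tower $B$ of height $N$ over $A$ such that $B\otimes\cH(x)$ splits $\xi$. Let $S$ be the colimit of the rings $A_U$ over the neighborhoods of $x$. An element $\phi$ with $\phi(x)\neq 0$ is a unit near $x$, and one with $|\phi(x)|<1$ is topologically nilpotent near $x$. So $S$ is local, and it is henselian by Lemma \ref{hensel}. Its residue field $k_x$ is dense in $\cH(x)$.

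Apply Lemma \ref{hensel} also to $S^+=\{|\phi(x)|\leq 1\}$ and $I=\{|\phi(x)|<1\}$. It shows that the valued field $k_x$ is henselian. Hence $k_x$ and its completion $\cH(x)$ have the same absolute Galois group, and
\[\varinjlim H^q(B\otimes A_U)=H^q(B\otimes S)=H^q(B\otimes k_x)=H^q(B\otimes\cH(x)).\]

(b) Lift a splitting tower from $A/fA$ to a tower $B$ over $A$. Let $S$ be the colimit of the rings of the domains $\{|f|\leq 2^{-k}\}$. Then $S/fS=A/fA$, and each element of $fS$ becomes topologically nilpotent for large $k$. By Lemma \ref{hensel} and Gabber's theorem, $B\otimes S$ splits $\xi$. This already happens at a finite stage.
\end{proof}

\section{Splitting symbols over valued fields}\label{local}

In this section $\ell=p$. Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field has characteristic $p$ and $p$-rank $n$. Let $L\supset K$ be a field which is complete for an absolute value extending that of $K$. Assume that $\zeta_p\in L$, and that $L$ has a dense subfield $L_0\supset K$ of transcendence degree at most $e$ over $K$. By Krasner's lemma, finite extensions of $L$ satisfy the same assumptions. Put
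\[\delta=n+1+e.\]
We repeatedly use the estimate
\begin{equation}\label{frob}
\Bigl|\Bigl(\sum a_i\Bigr)^p-\sum a_i^p\Bigr|\leq |p|\max|a_i|^p.
\end{equation}
We also use that every finite-dimensional ultrametric normed space over $K$ has an orthogonal basis.

The first two lemmas say that $L$ has $p$-rank at most $\delta$, up to an error of relative size $|p|$.

\begin{lemma}\label{linear}
Let $V$ be an ultrametric normed $K$-vector space of finite dimension $D$, and let $v_1,\dots,v_m\in V$ with $m>p^{n+1}D$. Then there are $\lambda_i\in K$, not all zero, with
\[\Bigl|\sum\lambda_i^pv_i\Bigr|\leq|p|\max|\lambda_i^pv_i|.\]
\end{lemma}
\begin{proof}
Choose a uniformizer $\pi$ and lifts of a $p$-basis of the residue field. Let $b_k$ run over the $p^{n+1}$ monomials in these elements with exponents less than $p$. Any $a\in K$ can be written as $\sum c_k^pb_k+a'$ with $|c_k^pb_k|\leq |a|$ and $|a'|\leq|\pi a|$. Repeating this for $a'$ finitely many times, and collecting terms by \eqref{frob}, we can arrange that $|a'|\leq |pa|$.

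Let $(w_j)$ be an orthogonal basis of $V$. Applying the above to each coordinate, write
\[v_i=\sum_{j,k}c_{ijk}^p\,b_kw_j+v_i',\qquad |c_{ijk}^pb_kw_j|\leq|v_i|,\quad |v_i'|\leq|p||v_i|.\]
The $p^{n+1}D$ linear equations $\sum_i\lambda_ic_{ijk}=0$ have a nonzero solution. For this solution, \eqref{frob} gives $|\sum_i\lambda_i^pc_{ijk}^p|\leq |p|\max_i|\lambda_ic_{ijk}|^p$ for all $j,k$. The lemma follows.
\end{proof}

The count in the next proof is modeled on the theorem of Tsen and Lang.

\begin{lemma}\label{rank}
Let $f_1,\dots,f_m\in L^*$ with $m>p^\delta$. Then there are $c_i\in L$, not all zero, with
\[\Bigl|\sum c_i^pf_i\Bigr|\leq|p|\max|c_i^pf_i|.\]
\end{lemma}
\begin{proof}
Changing $f_i$ by an element of absolute value at most $|pf_i|$ does not affect the assertion, so we may assume $f_i\in L_0$. Let $V_k$ be the $K$-span of the monomials of degree at most $k$ in the $f_i$. For large $k$, its dimension is a polynomial in $k$ of degree at most $e$. As $m>p^{n+1}p^e$, we can choose $k$ with
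\[m\dim V_k>p^{n+1}\dim V_{pk+1}.\]
Let $(w_j)$ be an orthogonal basis of $V_k$. Apply Lemma \ref{linear} to the elements $w_j^pf_i$ of $V_{pk+1}$, and let $\lambda_{ij}$ be the resulting scalars. Put $c_i=\sum_j\lambda_{ij}w_j$. Then $|c_i|=\max_j|\lambda_{ij}w_j|$, so the $c_i$ are not all zero. By \eqref{frob}, $c_i^p$ differs from $\sum_j\lambda_{ij}^pw_j^p$ by at most $|p||c_i|^p$. This gives the required inequality.
\end{proof}

We now construct a substitute for the field $L^{1/p}$ of characteristic $p$. For discrete valuations this role is played by Srimathy's pseudo-perfect extensions, described in \cite[\S1]{Dut}.

\begin{proposition}\label{roots}
Let $|p|<\varepsilon<1$. There is a field $L'$, obtained by adjoining $p$-th roots of at most $\delta$ elements of $L$, such that every element of $L^*$ has the form $y^p(1-u)$ with $y,u\in L'$ and $|u|\leq\varepsilon$.
\end{proposition}
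\begin{proof}
Put $\omega=|p|^{1/p}$ and $\Sigma=\{z\in\overline L: z^p\in L\}$. The set $\Sigma$ contains $L$ and is closed under multiplication. It has two further properties.
\begin{enumerate}
\item[(i)] If $z_i\in\Sigma$, then some $z\in\Sigma$ satisfies $|z-\sum z_i|\leq\omega\max|z_i|$.
\item[(ii)] If $z_1,\dots,z_m\in\Sigma$ are nonzero and $m>p^\delta$, then $|\sum c_iz_i|\leq\omega\max|c_iz_i|$ for some $c_i\in L$, not all zero.
\end{enumerate}
For (i), note that $(\sum z_i)^p-\sum z_i^p$ is the product of the differences $\sum z_i-z$, where $z$ runs over the $p$-th roots of $\sum z_i^p$, and use \eqref{frob}. Property (ii) follows from Lemma \ref{rank} and \eqref{frob}.

Choose $\theta<1$ so close to $1$ that $\eta=\omega\theta^{-p(\delta+1)}$ satisfies $\eta^p<\varepsilon$. We build fields $L=M_0\subset M_1\subset\cdots$, where $M_j$ has an $L$-basis $E_j\subset\Sigma$ with $p^j$ elements such that
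\begin{equation}\label{orth}
\Bigl|\sum_{w\in E_j}c_ww\Bigr|\geq\theta^{pj}\max|c_ww|\qquad\text{for all }c_w\in L.
\end{equation}
Since $\eta<1$, property (ii) forces $j\leq\delta$. Start with $E_0=\{1\}$.

Suppose that $M_j$ is constructed and that some $z\in\Sigma$ has $\Delta=\dist(z,M_j)>\eta|z|$. Choose $y\in M_j$ with $|z-y|\leq\min(\Delta/\theta,|z|)$. Then $|y|\leq|z|$. By \eqref{orth}, the terms in the expansion of $y$ in the basis $E_j$ have absolute value at most $\theta^{-pj}|z|$. By (i), there is $\beta\in\Sigma$ with
\[|\beta-(z-y)|\leq\omega\theta^{-pj}|z|<\Delta.\]
Hence $|\beta|=|z-y|$ and $\dist(\beta,M_j)=\Delta\geq\theta|\beta|$. The field $M_{j+1}=M_j(\beta)$ has degree $p$ over $M_j$.

Let $r$ be algebraic of degree less than $p$ over $M_j$. Its minimal polynomial stays irreducible over $M_{j+1}$, so all its conjugates are at the same distance from $\beta$. Their average $\bar r$ lies in $M_j$, and their number is prime to $p$. Therefore
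\[|\beta-r|\geq|\beta-\bar r|\geq\theta|\beta|,\]
and so $|\beta-r|\geq\theta\max(|\beta|,|r|)$. Factoring a polynomial of degree less than $p$ into linear factors, and using the multiplicativity of the Gauss norm, we get
\[\Bigl|\sum_{i<p}a_i\beta^i\Bigr|\geq\theta^{p-1}\max|a_i\beta^i|\qquad\text{for all }a_i\in M_j.\]
Thus $E_{j+1}=\{w\beta^i: w\in E_j,\ 0\leq i<p\}$ satisfies \eqref{orth}.

The construction stops at some $L'=M_j$ with $j\leq\delta$. At that point $\dist(z,L')\leq\eta|z|$ for all $z\in\Sigma$. So every nonzero $z\in\Sigma$ equals $y(1+v)$ with $y\in L'$ and $|v|\leq\varepsilon^{1/p}$. Since $|(1+v)^p-1|\leq\varepsilon$, taking $p$-th powers finishes the proof.
\end{proof}

\begin{theorem}\label{localbound}
For $q\geq 2$, every $\xi\in H^q(L)$ satisfies $h^{\mathrm{rad}}(\xi)\leq\delta$ if $p$ is odd, and $h^{\mathrm{rad}}(\xi)\leq 2\delta$ if $p=2$.
\end{theorem}
\begin{proof}
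It suffices to split all symbols $(f,g)$ with $f,g\in L^*$ at once. We use a standard identity, which also underlies Kato's filtration. Let $u,v$ lie in a finite extension of $L$, with $0<|u|,|v|<1$, and put $w=uv/(1-u)$. Then $1-u(1-v)=(1-u)(1+w)$, and the Steinberg relation gives
\begin{equation}\label{steinberg}
(1-u,1-v)=(u(1-v),1+w).
\end{equation}
If $|uv|<|p|^{p/(p-1)}$, then $1+w$ is a $p$-th power and the symbol vanishes.

For odd $p$, choose $\varepsilon>|p|$ with $\varepsilon^2<|p|^{p/(p-1)}$. The field $L'$ of Proposition \ref{roots} then splits all symbols.

For $p=2$, choose $\varepsilon>|2|$ with $\varepsilon^3<|4|$. By \eqref{steinberg}, over $L'$ each symbol takes the form $(a,1+w)$ with $|w|\leq\varepsilon^2$. Apply Proposition \ref{roots} to $L'$. In the resulting field $a$ is a square times $1-u'$ with $|u'|\leq\varepsilon$. The symbol vanishes there because $|u'w|<|4|$.
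\end{proof}

For $L=K$ and odd $p$ this is Srimathy's bound $n+1$. We need it for the following fields.

\begin{corollary}\label{points}
Let $R$ be of type $(n,d)$ and $p$-torsion free, and take $t=p$. Let $x\in X(R[1/p])$, and let $L$ be a finite extension of $\cH(x)$ containing $\zeta_p$. Then $h^{\mathrm{rad}}(\xi)\leq 2(n+d)$ for all $\xi\in H^q(L)$ with $q\geq 2$.
\end{corollary}
\begin{proof}
Let $\fp\ni p$ be the center of $x$. Since $\fp$ is finitely generated, the map from $R_\fp$ to the valuation ring of $\cH(x)$ extends to the completion $\widehat{R_\fp}$. Its image $D$ is a complete local domain of characteristic $0$. By Cohen's theorem, $D$ is finite over a subring $W[[z_1,\dots,z_e]]$, where $W$ is a complete discrete valuation ring with residue field $\kappa(\fp)$, and $e+1\leq\hgt\fp$.

Put $K=W[1/p]$. As $|z_i|<1$, the closure of $K(z_1,\dots,z_e)$ in $\cH(x)$ contains $W[[z_1,\dots,z_e]]$. Adjoining $D$ to this closure gives a finite extension, which is complete and hence equal to $\cH(x)$. So $L$ has a dense subfield of transcendence degree at most $e$ over $K$.

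Let $\mathfrak m\supset\fp$ be a maximal ideal. By Kunz's formula \cite[Proposition 2.3]{Kun}, the $p$-rank of $\kappa(\fp)$ is the $p$-rank of $\kappa(\mathfrak m)$ plus $\dim R_{\mathfrak m}/\fp R_{\mathfrak m}$. Thus Theorem \ref{localbound} applies with
\[\delta\leq n+\dim R_{\mathfrak m}/\fp R_{\mathfrak m}+\hgt\fp\leq n+d.\qedhere\]
\end{proof}

\section{The period-index bound}\label{global}

We return to an arbitrary prime $\ell$.

\subsection{Gluing}\label{gluing}

The first lemma shows that splitting classes on many disjoint cells of a grid costs no more than splitting them on one cell.

\begin{lemma}\label{extend}
Let $A$ be of level $d$ and let $g_1,\dots,g_m\in A$. For each $i$, let $\mathcal I_i$ be a finite family of disjoint intervals. Call the domains $\{|g_1|\in I_1,\dots,|g_m|\in I_m\}$ with $I_i\in\mathcal I_i$ the cells. Suppose that on each cell $U$ we are given $\eta_U\in H^q(A_U)$ with $h(\eta_U)\leq N$. Then there is a single tower $B$ of height $N$ over $A$ such that $B\otimes A_U$ splits $\eta_U$ for every cell $U$.
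\end{lemma}
\begin{proof}
Put $A'=\prod_UA_U$. Let $A''\subset A'$ be the closure of the ring of fractions $a/c$ with $a,c\in A$ and $c$ invertible in $A'$. By Lemmas \ref{product} and \ref{approx}, it suffices to prove that $A''=A'$.

Choose a number $2^{-a/b}$, with $b>0$, strictly between two consecutive intervals of $\mathcal I_i$, and put $w=g_i^b/t^a$. On the cells below this number $w$ is topologically nilpotent, and on those above it $w^{-1}$ is. As $k\to\infty$, the elements $(1+w^k)^{-1}$ of $A''$ converge to the idempotent which is $1$ on the former cells and $0$ on the latter. It follows that $A''$ contains the idempotent of each cell. So it is a product of closed subrings $A''_U\subset A_U$, each containing the image of $A$.

It remains to show that $g_i^{-1}\in A''_U$ if $0\notin I_i$. If $I_i$ is the lowest interval of $\mathcal I_i$, then $g_i$ is invertible in $A'$ and this is clear. Otherwise take $w$ as above, for a number below $I_i$. In $A_U$ we have
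\[w^{-1}=\sum_{k\geq 1}(1+w)^{-k},\qquad g_i^{-1}=g_i^{b-1}t^{-a}w^{-1}.\qedhere\]
\end{proof}

\begin{definition}
Let $\xi\in H^q(A)$. We say that $h(\xi)\leq a$ \emph{locally along} $g_1,\dots,g_m$ if every point of $[0,\infty)^m$ has a box neighborhood $I_1\times\dots\times I_m$ such that $h(\xi|_U)\leq a$ for $U=\{|g_i|\in I_i\text{ for all }i\}$. When $a=0$, we say that $\xi$ \emph{vanishes locally along} $g_1,\dots,g_m$.
\end{definition}

For $m=0$ the condition just says that $h(\xi)\leq a$.

\begin{proposition}\label{slice}
Let $\fC$ be a class of rings of level $d$ which is stable under passing to domains and to finite algebras. Let $q\geq 2$, and suppose that $h\leq b$ on $H^{q-1}(A')$ for all $A'\in\fC$. Let $A\in\fC$ and $\xi\in H^q(A)$. If $h(\xi)\leq a$ locally along $g_1,\dots,g_m$, then
\[h(\xi)\leq(m+1)a+\binom{m+1}{2}b.\]
\end{proposition}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Choose $C\in 2^\Q$ with $|g_i|<C$ on $X(A)$ for all $i$.

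\emph{Step 1. After a tower $B$ of height $(m+1)a$, the class vanishes locally along $g_1,\dots,g_m$.}

By compactness there is $\varepsilon>0$ such that $h(\xi|_U)\leq a$ whenever $U$ is defined by a box in $[0,C]^m$ with sides shorter than $\varepsilon$. We use the covering by $m+1$ grids familiar from dimension theory \cite{Ost}. Choose $m+1$ finite families of open gaps in $(0,C)$, with endpoints in $2^\Q$, such that all the gaps have disjoint closures. Choose them so that removing any one family cuts $[0,C]$ into intervals shorter than $\varepsilon$.

Using one family in every coordinate defines a system of cells. By Lemma \ref{extend}, a tower of height $a$ splits $\xi$ over all of these cells. Let $B$ be the tensor product of the $m+1$ towers obtained in this way.

Each coordinate of a point of $[0,C)^m$ lies in the closure of a gap for at most one family. So for some family, the point is interior to the box of a cell. Near a point with a coordinate at least $C$, the corresponding domain is empty. This proves Step 1.

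\emph{Step 2. We have $h(\xi_B)\leq b$ locally along $g_1,\dots,g_{m-1}$.}

Fix a point of $[0,\infty)^{m-1}$. By compactness of $[0,C]$, it has a box neighborhood, defining a domain $Z$ of $B$, for which there is a subdivision $0=\rho_0<\dots<\rho_r=C$ such that $\xi_B$ vanishes on each
\[Z_i=Z\cap\{|g_m|\in[\rho_{i-1},\rho_i]\}.\]
Let $U$ be the union of the $Z_i$ with $i$ odd, and $V$ the union of those with $i$ even. Then $Z=U\cup V$, and $U\cap V$ is the disjoint union of the domains $W_i=Z\cap\{|g_m|=\rho_i\}$ for $0<i<r$. By \eqref{MV}, we have $\xi_B|_Z=\partial\eta$ for some $\eta=(\eta_i)$ with $\eta_i\in H^{q-1}(B_{W_i})$.

By hypothesis $h(\eta_i)\leq b$. Lemma \ref{extend}, applied to the ring $B_Z$, gives one tower of height $b$ over $B_Z$ which splits all the $\eta_i$. As $\partial$ is natural, this tower splits $\xi_B|_Z$. This proves Step 2.

By induction, $h(\xi_B)\leq mb+\binom m2b=\binom{m+1}2b$.
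\end{proof}

\subsection{From valuations to rings}\label{transfersec}

A finite cover of $X(A)$ may involve arbitrarily many functions. To apply Proposition \ref{slice}, we must replace them by a number of functions that is bounded in terms of $d$.

\begin{theorem}\label{transfer}
Let $A$ be a ring of level $d\geq 1$, and let $q\geq 1$ and $s\geq 0$. Assume the following.
\begin{enumerate}
\item[$(*)$] For every $x\in X(A)$, every finite extension $L$ of $\cH(x)$ and every $i$ with $2\leq i\leq q$, we have $h\leq s$ on $H^i(L)$.
\end{enumerate}
Then every $\xi\in H^q(A)$ satisfies
\[h(\xi)\leq d^{3q-3}\max(s,2d-1).\]
The same holds with $h^{\mathrm{rad}}$ in place of $h$ in both the hypothesis and the conclusion.
\end{theorem}
\begin{proof}
We use induction on $q$. The case $q=1$ is Lemma \ref{degreeone}. Let $q\geq 2$, and let $\fC$ be the class of all rings of level $d$ satisfying $(*)$. By \S\ref{tate}, it is stable under passing to domains and to finite algebras. By induction, Proposition \ref{slice} applies to $\fC$ with
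\[b=d^{3q-6}\max(s,2d-1).\]
Define $a_1=s$ and $a_j=a_{j-1}+js+\bigl(\binom j2+1\bigr)b$. We prove by induction on $j$, for $1\leq j\leq d$, that $h(\xi)\leq a_j$ whenever $A=R[1/t]$ lies in $\fC$ and has level $j$.

\emph{Step 1. Choice of functions.}

By $(*)$ and Lemma \ref{spread}(a), every point $x$ has a neighborhood $U_x$ with $h(\xi|_{U_x})\leq s$. Consider the open subsets of $X(A)$ defined by the interiors of the corresponding intervals. Finitely many of them cover $X(A)$. Let $f_1,\dots,f_M$ be all the functions used to define these. By the Lebesgue number lemma, there is $\varepsilon>0$ with the following property.
\begin{enumerate}
\item[(P)] If $U$ is a domain and each $|f_i|$ varies by less than $\varepsilon$ on $X(A_U)$, then $h(\xi|_U)\leq s$.
\end{enumerate}
Indeed, such a domain is contained in one of the $U_x$.

Adding $t^k$ to $f_i$ changes $|f_i|$ by at most $2^{-k}$. For large $k$ this preserves (P), with a smaller $\varepsilon$. The differences $t^k-t^{k'}$ are units of $A$, so a given prime contains $f_i+t^k$ for at most one $k$. We may therefore assume that $f=f_1\cdots f_M$ lies in no minimal prime of $A$. The image of $R$ in $A/fA$ then has dimension at most $j-1$. Thus $A/fA$ has level $j-1$.

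\emph{Step 2. Away from the zeros of $f$.}

Let $Y=\{|f|\in[\rho,C]\}$ with $\rho>0$. We claim that
\begin{equation}\label{away}
h(\xi|_Y)\leq js+\binom j2b.
\end{equation}
The $f_i$ are units on $Y$. Let $T\subset\R^M$ be the image of $X(A_Y)$ under the map $(\log_2|f_i|)_i$. It is compact. By \eqref{abh}, the coordinates of any point of $T$, together with $1$, span a $\Q$-vector space of dimension at most $j$. So $T$ is contained in the union of the countably many rational affine subspaces of dimension at most $j-1$.

Let $\lambda\colon\R^M\to\R^{j-1}$ be given by a matrix with positive, algebraically independent entries. It is injective on each of these subspaces. Hence every fiber $T_w=T\cap\lambda^{-1}(w)$ is countable and compact.

The projection of $T_w$ to any coordinate axis has dense open complement. We can therefore choose a finite union $G_w$ of hyperplanes, each given by setting one coordinate equal to a rational number, which misses $T_w$. We choose it fine enough that each $|f_i|$ varies by less than $\varepsilon$ on every piece into which $G_w$ cuts $T$. The compact set $\lambda(T\cap G_w)$ does not contain $w$. By the Lebesgue number lemma again, there is $\gamma>0$ such that every subset $T'\subset T$ with $\operatorname{diam}\lambda(T')\leq 3\gamma$ misses some $G_w$.

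Choose a matrix $\lambda'$ with positive rational entries which is within $\gamma$ of $\lambda$ on $T$. Every $T'\subset T$ with $\operatorname{diam}\lambda'(T')\leq\gamma$ then misses some $G_w$. Clear the denominators of $\lambda'$, and use its rows as exponents to define monomials $u_1,\dots,u_{j-1}$ in the $f_i$.

Let $U\subset Y$ be defined by requiring $(|u_1|,\dots,|u_{j-1}|)$ to lie in a sufficiently small box. The $|u_i|$ are bounded away from zero on $Y$, so the image of $X(A_U)$ in $T$ misses some $G_w$. The hyperplanes of $G_w$ then split $U$ into a finite disjoint union of domains, to each of which (P) applies. By Lemma \ref{product}, $h(\xi|_U)\leq s$.

Thus $h(\xi|_Y)\leq s$ locally along $u_1,\dots,u_{j-1}$. Proposition \ref{slice} gives \eqref{away}.

\emph{Step 3. Conclusion.}

If $j=1$, then $A/fA=0$. So $f$ is a unit, we can take $Y$ to be the whole space, and \eqref{away} gives $h(\xi)\leq s$.

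Let $j\geq 2$. By induction, $h(\xi_{A/fA})\leq a_{j-1}$. By Lemma \ref{spread}(b), a tower of height $a_{j-1}$ splits $\xi$ over some $\{|f|\leq 2^{-k}\}$. Take $Y=\{|f|\in[2^{-k-1},C]\}$ with $C$ large. By \eqref{away} and Lemma \ref{extend}, a tower of height $js+\binom j2b$ over $A$ splits $\xi$ over $Y$. Over the tensor product of the two towers, $\xi$ vanishes locally along $f$. By Proposition \ref{slice}, $b$ further steps split it. Hence $h(\xi)\leq a_j$.

Finally, since $s\leq b$,
\[a_d=\binom{d+1}2s+\Bigl(\binom{d+1}3+d-1\Bigr)b\leq d^2s+(d^3-d^2)b\leq d^3b.\qedhere\]
\end{proof}

\subsection{Main Theorem}

\begin{theorem}\label{main}
Let $R$ be of type $(n,d)$, let $q\geq 1$, and put $N=2(n+d)d^{3q-3}$. Let $A$ be a finite $R[1/p]$-algebra containing $\zeta_p$. Then every class in $H^q(A,\Z/p)$ is split by a radical tower of height $N$.
\end{theorem}
\begin{proof}
We may replace $R$ by its image in $R[1/p]$. Then $A$ has level $d$, with $t=p$. By Corollary \ref{points}, it satisfies $(*)$ for $h^{\mathrm{rad}}$ with $s=2(n+d)$. Apply Theorem \ref{transfer}.
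\end{proof}

\begin{corollary}\label{index}
Let $R$, $q$ and $N$ be as in Theorem \ref{main}. For all $k\geq 1$ and $i\in\Z$, every class in $H^q(R[1/p],\mu_{p^k}^{\otimes i})$ is split by a finite free algebra of rank $(p-1)p^{kN}$.

In particular, taking $q=2$, every class $\alpha\in\Br(R[1/p])$ of $p$-power period is represented by an Azumaya algebra of degree $(p-1)\per(\alpha)^N$.
\end{corollary}
\begin{proof}
Adjoin a root of the cyclotomic polynomial. The coefficient sheaf then has a filtration with $k$ quotients isomorphic to $\Z/p$. After splitting the image of the class in the cohomology of the top quotient, the class comes from the next subsheaf. So $k$ applications of Theorem \ref{main} suffice.

A Brauer class of period $p^k$ lifts to $H^2(R[1/p],\mu_{p^k})$. A Brauer class split by a finite free algebra of rank $r$ is represented by an Azumaya algebra of degree $r$.
\end{proof}

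A complete local ring is complete along every element of its maximal ideal. Theorem \ref{transfer} therefore reaches all classes over its fraction field, provided that $(*)$ can be checked.

\begin{theorem}\label{fields}
Let $R$ be a complete noetherian local domain of dimension $d\geq 1$ with fraction field $F$, let $\ell$ be invertible in $R$, and let $q\geq 1$. Suppose that all classes in $H^j(E,\Z/\ell)$, $2\leq j\leq q$, have index dividing $\ell^s$ whenever $E$ is finitely generated of transcendence degree less than $\hgt\fp$ over some $\kappa(\fp)$. Then every class in $H^q(F,\mu_\ell^{\otimes i})$, for any $i$, has index dividing $\ell^{(s+2d)d^{3q-3}}$.
\end{theorem}
\begin{proof}
The class comes from $R[1/t]$ for some nonzero $t$ in the maximal ideal. Put $A=R[1/t]\otimes\Z[\zeta_\ell]$. We check $(*)$ for $A$.

Let $L\ni\zeta_\ell$ be finite over $\cH(x)$, where $x\in X(R[1/t])$ has center $\fp$. By \eqref{abh}, the value group of $L$ has rational rank at most $d$. So there are $\pi_1,\dots,\pi_d\in L^*$ which, together with the units of the valuation ring, generate $L^*/L^{*\ell}$. Any class in $H^j(L)$ is then the sum of a class $\eta$, which is a sum of symbols of units, and of symbols with some entry $\pi_i$. The latter are split by $d$ radical steps.

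By \eqref{abh}, the residue field of $L$ has transcendence degree less than $\hgt\fp$ over $\kappa(\fp)$. So the reduction of $\eta$ comes from a field $E$ as in the statement, and has index dividing $\ell^s$. Separable splitting fields of the reduction lift to unramified splitting fields of $\eta$. By Lemma \ref{sylow}, $h(\eta)\leq s+1$.

Thus $(*)$ holds with $s+d+1\leq s+2d$ in place of $s$. Theorem \ref{transfer} gives a splitting algebra over $F$ whose dimension has $\ell$-adic valuation at most $(s+2d)d^{3q-3}$. This dimension is an integer combination of the degrees of its residue fields, and all of these split the class.
\end{proof}

\section{Symbol length}\label{length}

Krashen \cite{Kra} derives bounds for symbol length from bounds for splitting degrees over a field and its finite extensions. We follow the same plan. Our bounds hold over $A$ but not over its fraction field, so the dimension shifting has to be done with sheaves on $\Spec A$.

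In this section $R$ is of type $(n,d)$, and $A=R[1/p]$ is a domain containing $\zeta_p$, with fraction field $F$. Fix $q\geq 1$, let $N$ be as in Theorem \ref{main}, and put $S=\Spec A$. A \emph{sheaf} is a constructible \'etale sheaf of $\F_p$-vector spaces on $S$. Its \emph{rank} is the dimension of its generic stalk.

\begin{lemma}\label{efface}
Let $\mathcal F$ be a sheaf of rank $r$, and let $\eta\in H^j(S,\mathcal F)$ with $1\leq j\leq q$. There is an injection of $\mathcal F$ into a sheaf of rank at most $rp^{r^2+rN}$ which sends $\eta$ to zero.
\end{lemma}
\begin{proof}
The generic stalk becomes constant over a Galois extension $F_1/F$ of degree at most $|\GL_r(\F_p)|\leq p^{r^2}$. Let $\widetilde S$ be the normalization of $S$ in $F_1$. On a normal integral scheme, a constant sheaf is the direct image of its restriction to the generic point. So there is a map $\mathcal F|_{\widetilde S}\to\F_p^r$ which is generically an isomorphism.

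Since $\mathcal F$ is constructible, this map descends to an integral scheme $S_1$ with function field $F_1$ and with $\pi\colon S_1\to S$ finite. The kernel of the adjoint map $\mathcal F\to\pi_*\F_p^r$ is supported on a proper closed subset $Z\subset S$. By \cite[IX, Proposition 2.14]{SGA4}, the sheaf $\mathcal F|_Z$ embeds in $\pi'_*\F_p$ for some finite morphism $\pi'\colon S_2\to Z$. We obtain an injection
\[\mathcal F\hookrightarrow\pi_*\F_p^r\oplus\pi'_*\F_p.\]

The image of $\eta$ consists of $r$ classes on $S_1$ and one class on $S_2$. By Theorem \ref{main}, they are split by a cover of $S_1$ of degree $p^{rN}$ and by a finite cover of $S_2$. Replacing $S_1$ and $S_2$ by these covers keeps the map injective and sends $\eta$ to zero. The second summand has rank zero, which gives the bound.
\end{proof}

\begin{lemma}\label{versal}
Let $\Gamma$ be a finite group and let $c\in H^q(\Gamma,\F_p)$. There is an integer $m$ such that, for every field $E\supset\Q(\zeta_p)$ and every continuous homomorphism from its absolute Galois group to $\Gamma$, the pullback of $c$ is a sum of at most $m$ symbols.
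\end{lemma}
\begin{proof}
Embed $\Gamma$ in some $\GL_k$ over $\Q(\zeta_p)$, and put $Y=\GL_k/\Gamma$. The $\Gamma$-torsor $\GL_k\to Y$ turns $c$ into a class $c_Y\in H^q(Y,\F_p)$. By Hilbert's Theorem 90, every $\Gamma$-torsor over $E$ is the fiber over some point of $Y(E)$.

At the generic point of any integral closed subscheme of $Y$, the class $c_Y$ is a finite sum of symbols. The same identity holds on a dense open subset of that subscheme. By noetherian induction, finitely many such identities cover all points of $Y$.
\end{proof}

\begin{theorem}\label{symbols}
There is a constant $C=C(p,n,d,q)$ such that, for every $\xi\in H^q(A,\Z/p)$, the class $\xi_F$ is inflated from a Galois extension of $F$ of degree at most $C$, and is a sum of at most $C$ symbols.
\end{theorem}
\begin{proof}
Put $\mathcal F_0=\F_p$ and $\xi_0=\xi$. Given $\xi_i\in H^{q-i}(S,\mathcal F_i)$ with $i<q$, choose $\mathcal F_i\hookrightarrow\mathcal G_i$ by Lemma \ref{efface}, and put $\mathcal F_{i+1}=\mathcal G_i/\mathcal F_i$. Then $\xi_i$ is the coboundary of a class $\xi_{i+1}\in H^{q-i-1}(S,\mathcal F_{i+1})$. We obtain an exact sequence
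\[0\to\F_p\to\mathcal G_0\to\dots\to\mathcal G_{q-1}\to\mathcal F_q\to 0\]
in which all ranks are bounded in terms of $p$, $N$ and $q$. The class $\xi$ is the iterated coboundary of a global section of $\mathcal F_q$.

Pass to generic stalks. The absolute Galois group of $F$ acts on the whole sequence through a finite quotient $\Gamma$ of bounded order. The same iterated coboundary, computed for $\Gamma$, is a class $c\in H^q(\Gamma,\F_p)$ which inflates to $\xi_F$. Only finitely many pairs $(\Gamma,c)$ can occur, up to isomorphism. Lemma \ref{versal} now gives the bound on the number of symbols.
\end{proof}

\begin{remark}
For $d=1$, the theorem bounds the symbol length in every degree over all complete discretely valued fields of mixed characteristic $(0,p)$ which contain $\zeta_p$ and have residue field of $p$-rank $n$. No passage to an extension of degree prime to $p$ is needed.
\end{remark}

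\section{Examples}\label{examples}

\subsection{Three-dimensional local domains}

In dimension three, the hypothesis of Theorem \ref{fields} follows from known results.

\begin{corollary}\label{three}
There is an absolute constant $c$ with the following property. Let $R$ be a complete noetherian local domain of dimension $3$ whose residue field $k$ is algebraically closed of characteristic $0$, and let $F$ be its fraction field. Then for every prime $\ell$ and every $q\geq 1$, all classes in $H^q(F,\Z/\ell)$ have index dividing $\ell^c$.
\end{corollary}
\begin{proof}
The field $F$ has cohomological dimension $3$, so we may assume $q\leq 3$. The fields $E$ in Theorem \ref{fields} are of three kinds: function fields in at most two variables over $k$, function fields in at most one variable over $k((t))$, and finite extensions of $k((x,y))$. All have cohomological dimension at most $2$. Their Brauer classes of period $\ell$ have index dividing $\ell^2$, by \cite{dJ}, \cite[Theorem 5.5]{HHK09} and \cite{COP} respectively. So Theorem \ref{fields} applies with $s=2$.
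\end{proof}

\subsection{A lower bound}

The algebras constructed in \cite{BH} extend over affinoid tori. They show that the exponent in Theorem \ref{main} has to grow with both $n$ and $d$.

\begin{proposition}\label{lower}
For all $p$, all $n\geq 0$ and all $d\geq 1$, there is a ring $R$ of type $(n,d)$ containing $\zeta_p$, and a class in $H^2(R[1/p],\Z/p)$, such that every finite free algebra splitting this class has rank divisible by $p^{n+d}$.
\end{proposition}
\begin{proof}
Let $K\ni\zeta_p$ be a complete discretely valued field of characteristic $0$ with uniformizer $\pi$ and residue field $\F_p(x_1,\dots,x_n)$. Let $R$ be the $\pi$-adic completion of $\mathcal O_K[T_1^{\pm1},\dots,T_{d-1}^{\pm1}]$, and put $m=n+d-1$. Let $a_1,\dots,a_m$ consist of lifts of the $x_i$ followed by the $T_i$, and put $a_0=1$ and $a_{m+1}=\pi$.

The Artin--Schreier torsor $y^p-y=\bar a_i$ over $R/\pi R$ lifts to a class $\chi_i\in H^1(R,\Z/p)$. Put
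\[\xi=\sum_{i=0}^m\chi_i\cup(a_{i+1}).\]
The completion of the fraction field of $R$ at $\pi$ has residue field $\F_p(\bar a_1,\dots,\bar a_m)$. Over this completion, $\xi$ is the class of
\[[1,a_1)\otimes[a_1,a_2)\otimes\dots\otimes[a_m,\pi).\]
This algebra has index $p^{m+1}$ by \cite[Theorem 5.2]{BH}.
\end{proof}

For fixed $d$ and $q$, the bound of Theorem \ref{main} is linear in $n$, and for $q=2$ Proposition \ref{lower} shows that this growth is correct. The dependence on $d$ and $q$ comes from the gluing argument, and we do not know how much of it is necessary.

\begin{question}
Is there an absolute constant $c$ such that Theorem \ref{main} holds with $N=n+cd$, for all $p$ and $q$?
\end{question}

\end{document}
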